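\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{{\rm D}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\ldim}{\underline{\dim}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The dimension of harmonic measure]{The Bochner formula and the dimension\\ of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic measure of an arbitrary domain of $\R^n$, $n\geq3$, is carried by a set of Hausdorff dimension less than $n-0.705$. In particular, Bourgain's dimension gap does not close as $n\to\infty$. The upper bound $n-1/(n-1)$ conjectured by Bishop follows, and turns out not to be sharp in any dimension $n\geq3$. We evolve the Green function by the heat flow and compare a suitable $P$-function with that of a one-dimensional model. Integrating the Bochner formula against explicit weights then gives a monotonicity formula for an entropy.
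\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The object of this paper is the boundary behaviour of the Green function of a domain, that is, of the generalized solution to
\begin{equation}\label{eq:pb}
\left\{
\begin{array}{rcll}
-\Delta u&=&\delta_p&\text{in }\Om,\\
u&=&0&\text{on }\pa\Om,
\end{array}
\right.
\end{equation}
with $u$ vanishing also at infinity if $\Om$ is unbounded. Throughout, $n\geq3$, $\Om\subsetneq\R^n$ is open and connected, and $p\in\Om$. No regularity of $\pa\Om$ is assumed. Once extended to $\R^n$, the function $u$ satisfies $\Delta u=\omega-\delta_p$, where $\omega$ is the \emph{harmonic measure} of $\Om$ with pole at $p$. (A possible mass at infinity is disregarded.) We are interested in the quantities
\[
\dim\omega:=\inf\big\{\dim_{\mathcal H}S\,:\,\omega(\R^n\setminus S)=0\big\},
\qquad
b_n:=n-\sup_{\Om\subset\R^n}\dim\omega .
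\]
The number $b_n$ is known as \emph{Bourgain's constant}.

For smooth domains $\dim\omega=n-1$. In the plane, Makarov \cite{Mak} proved that $\dim\omega=1$ for simply connected domains, and Jones and Wolff \cite{JW} that $\dim\omega\leq1$ in general. In higher dimensions, Bourgain \cite{Bou} showed that $b_n>0$, while the examples of Wolff \cite{Wol} (see also \cite{LVV}) show that $b_n<1$. Bishop \cite{Bis} conjectured that
\begin{equation}\label{eq:bishop}
b_n=\frac1{n-1},\qquad\text{that is,}\qquad \sup_\Om\dim\omega=n-1+\frac{n-2}{n-1}.
\end{equation}
The best explicit estimates known to us are those of Badger and Genschaw \cite{BG}, who refined Bourgain's argument to obtain
\[
b_3\geq10^{-15},\qquad b_4\geq2\cdot10^{-26},\qquad b_n\geq c\,n^{-2n(n-1)}/\log n .
\]

Our approach comes from the work of Agostiniani and Mazzieri \cite{AM} on overdetermined problems. They use the potential to build an ansatz under which the model solution becomes an affine function on a half cylinder. They then integrate the Bochner formula against a weight solving an ordinary differential equation, chosen so that the bulk term has a sign and measures the failure of the splitting. We keep this mechanism, with two changes. Their conformal factor, a power of $u$, is replaced by a scale parameter and a weighted measure, both supplied by the heat flow. Their radial model is replaced by a flat one.

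To describe the heuristic, let $u$ be subharmonic, let $U(\cdot,t)$ be its convolution with the Gaussian of variance $t$, and set
\begin{equation}\label{eq:wP}
w:=\Delta U,\qquad P:=\frac{|\DD U|}{\sqrt t\,w}.
\end{equation}
Thus $w$ is the density of $\omega=\Delta u$ at scale $\sqrt t$. If $u$ is piecewise linear with a crease along $\{x_1=0\}$, then $P$ depends only on $x_1/\sqrt t$. Inverting this relation on a half-space, we associate with every $u$ a function $f$ of $P$, which is affine for the model.

The argument then has two steps. In the first we show that the entropy $\int w\log w$, corrected by a function of $P$ with logarithmic growth, increases at a definite rate as $t\to0$. This is where the Bochner formula is used. In the second we observe that, if $\omega$ has dimension $d>n-1$, then $\DD u$ vanishes $\omega$-almost everywhere, so that the correction cannot outgrow the entropy, whose rate is $n-d$. Comparing the two rates bounds $d$.

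Some further ingredients have a history. Integrals of $\log|\DD u|$ against harmonic measure are the basis of the planar arguments of Carleson \cite{Car} and of \cite{JW}. The derivative of the entropy along the heat flow is given by de Bruijn's identity \cite{Sta}. Heat flow monotonicity calibrated on a Gaussian half-space goes back to Bakry and Ledoux \cite{BL}.

\medskip
We now state the results. Let $\varphi(s)=(2\pi)^{-1/2}e^{-s^2/2}$ and $\Phi(s)=\int_{-\infty}^s\varphi$. We denote by $a$ the unique positive solution of
\begin{equation}\label{eq:a}
(1-a^2)\,\Phi(a)=a\,\varphi(a).
\end{equation}
It satisfies $0.705<a^2<0.706$, see Remark \ref{rm:a}. The lower dimension of a measure $\omega$ at a point $x$ is
\[
\ldim(\omega,x):=\liminf_{r\to0}\frac{\log\omega(B_r(x))}{\log r}.
\]

\begin{theorem}\label{thm:main}
Let $\omega$ be the harmonic measure of a domain of $\R^n$, $n\geq3$. Then $\ldim(\omega,x)\leq n-a^2$ for $\omega$-almost every $x$, and
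\[
\dim\omega\,\leq\, n-a^2\,<\,n-0.705 .
\]
\end{theorem}

In $\R^3$ this reads $\dim\omega<2.295$. Since $a^2>1/2$, the theorem decides both halves of \eqref{eq:bishop}.

\begin{corollary}\label{cor:bishop}
For every $n\geq3$ we have $b_n\geq a^2>1/(n-1)$. Hence the upper bound conjectured in \eqref{eq:bishop} is true, and the conjectured equality is false.
\end{corollary}

We do not claim that $a^2$ is optimal. The exact value of $b_n$, which lies in $[a^2,1)$, is not determined here.

The positivity of the Green function is needed only to know that its gradient vanishes, and Theorem \ref{thm:main} follows from a result on critical sets. Let $E(x)=-|x|^{2-n}/((n-2)|\Sph^{n-1}|)$, so that $\Delta E=\delta_0$. A subharmonic function $u\not\equiv-\infty$ can be written locally as $E*\mu+h$, where $\mu$ is the restriction of $\Delta u$ to a ball and $h$ is harmonic in that ball. At the points $x$ of the ball where $\int|x-y|^{1-n}\dd\mu(y)<\infty$ we set
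\begin{equation}\label{eq:Du}
\DD u(x):=\int\DD E(x-y)\dd\mu(y)+\DD h(x).
\end{equation}
This value does not depend on the ball. We let $\Crit(u)$ be the set where it is defined and equal to zero.

\begin{theorem}\label{thm:crit}
Let $u\not\equiv-\infty$ be subharmonic in a domain of $\R^n$, and let $\omega=\Delta u$. Then $\ldim(\omega,x)\leq n-a^2$ for $\omega$-almost every $x\in\Crit(u)$.
\end{theorem}

For subharmonic functions, this quantifies the fact that the absolutely continuous part of a measure-valued Laplacian vanishes almost everywhere on the critical set, for which we refer to \cite{ABC,APR}.

We finally state the monotonicity formula behind these results, in its global form. The dimension bounds use the localized version in Proposition \ref{prop:growth}.

\begin{theorem}\label{thm:mono}
There is an explicit increasing function $\Theta:[0,\infty)\to[0,\infty)$, independent of $n$ and with $\Theta(P)\leq C+\log(1+P)$, for which the following holds. If $\mu$ is a probability measure with compact support and $u=E*\mu$, then
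\[
t\,\longmapsto\,\int_{\R^n}w\,\big[\log w+\Theta(P)\big]\dd x+\frac{a^2}{2}\log t
\]
is nonincreasing on $(0,\infty)$.
\end{theorem}

\section{A parabolic reformulation of the problem}\label{sec:reform}

We call \emph{admissible} a function of the form $u=E*\mu+h$ such that
\begin{itemize}
\item $\mu$ is a finite nonnegative measure with compact support;
\item $h\in C^\infty(\R^n)$ is subharmonic, with bounded Hessian;
\item the measure $\omega:=\Delta u=\mu+\Delta h\dd x$ is not zero.
\end{itemize}
By Lemma \ref{lem:ext} in the Appendix, every subharmonic function is locally of this kind. In this section and in the next one, $u$ is admissible.

Let $\gamma_t(x)=(2\pi t)^{-n/2}e^{-|x|^2/2t}$ and $U(\cdot,t)=u*\gamma_t$. The functions $U$ and $w=\Delta U=\omega*\gamma_t$ are smooth on $\R^n\times(0,\infty)$, and
\[
2\pa_tU=w>0,\qquad 2\pa_tw=\Delta w.
\]
For each $t$ the set $\{\DD U=0\}$ is Lebesgue negligible. Indeed, since $\Delta U>0$, it is locally contained in a regular level set of some $\pa_iU$.

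At time $t$ we use the metric $t^{-1}g_{\R^n}$ and the measure $w\dd x$. In an orthonormal frame for this metric, the gradient and the weighted divergence are
\[
\na:=\sqrt t\,\DD,\qquad \Div Y:=\frac{\sqrt t}{w}\operatorname{div}(wY).
\]
Note that $\Div(\eta Y)=\eta\Div Y+\langle\na\eta,Y\rangle$. We introduce the scale invariant quantities
\[
v:=\na\log w,\qquad N:=\frac{\DD^2U}{w},\qquad Z:=\frac{\DD U}{\sqrt t\,w},\qquad \nu:=\frac{\DD U}{|\DD U|},
\]
so that $P=|Z|$ and $Z=P\nu$. From the equations for $U$ and $w$ we obtain
\begin{equation}\label{eq:div}
\Div Z=1,\qquad \Div v=\frac{2t\,\pa_tw}{w},
\end{equation}
and, on $\{\DD U\neq0\}$,
\begin{equation}\label{eq:P}
\na P=N\nu-Pv,\qquad 2t\,\pa_tP=\langle v,\nu\rangle-P-P\Div v.
\end{equation}

We next describe the model. On $[-a,\infty)$ define
\[
m(s):=\int_{-a}^s\varphi,\qquad z(s):=\frac{m(s)}{\varphi(s)}.
\]
Then $z'=1+sz$. The function $\varphi z'=\varphi+sm$ is positive at $-a$ and has derivative $m\geq0$, so $z'>0$. Hence $z$ is a smooth diffeomorphism of $[-a,\infty)$ onto $[0,\infty)$, and we can define $f$ by
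\begin{equation}\label{eq:f}
P=z(f).
\end{equation}
The function $f$ is locally Lipschitz in $(x,t)$, and smooth where $\DD U\neq0$. The first identity in \eqref{eq:P} becomes
\begin{equation}\label{eq:Nnu}
N\nu=z'(f)\,\na f+z(f)\,v.
\end{equation}

To see the meaning of \eqref{eq:f}, take $u_0(x)=\max\{x_1,0\}-\Phi(-a)\,x_1$ and put $s=x_1/\sqrt t$. Then $\pa_1U=\Phi(s)-\Phi(-a)$ and $w=\varphi(s)/\sqrt t$. On the half-space $\{s>-a\}$ we therefore have
\begin{equation}\label{eq:model}
f=s,\qquad \na f=\nu,\qquad N=\nu\otimes\nu,\qquad v=-f\nu .
\end{equation}
This half-space is the product of a Gaussian half-line with $\R^{n-1}$, and $f+a$ is the distance to its boundary.

\begin{remark}\label{rm:a}\upshape
The function $(1-\lambda^2)\Phi(\lambda)-\lambda\varphi(\lambda)$ equals $1/2$ at $\lambda=0$ and has derivative $-2\lambda\Phi(\lambda)$. So \eqref{eq:a} has exactly one positive root, which is less than $1$ and is characterized by $4\int_0^a\lambda\Phi(\lambda)\dd\lambda=1$. Equivalently,
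\[
a^2+\sqrt{\frac8\pi}\,\Big(\frac{a^3}{3}-\frac{a^5}{30}+\frac{a^7}{280}-\frac{a^9}{3024}+\cdots\Big)=1 .
\]
The series is alternating with decreasing terms. Its first three terms show that the left-hand side is less than $0.9994$ when $a^2=0.705$. Its first four show that the left-hand side exceeds $1.0008$ when $a^2=0.706$.

As for the origin of \eqref{eq:a}, the Gaussian average of $|v|^2=s^2$ over $\{s>-\lambda\}$ equals $1-\lambda\varphi(\lambda)/\Phi(\lambda)$. This is smallest at $\lambda=a$, where its value is $a^2$.
\end{remark}

\section{Consequences of the Bochner formula}\label{sec:bochner}

On $\{\DD U\neq0\}$, the Bochner formula $\frac12\Delta|\DD U|^2=|\DD^2U|^2+\langle\DD U,\DD w\rangle$ can be written as
\[
\Delta|\DD U|=\langle\nu,\DD w\rangle+\frac{|\DD^2U|^2-|\DD^2U\,\nu|^2}{|\DD U|}.
\]
Since $wN\nu=\DD|\DD U|$, in our notation this is
\begin{equation}\label{eq:bochner}
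\Div(N\nu)=\langle v,\nu\rangle+\frac{|N|^2-|N\nu|^2}{P}.
\end{equation}
The last term is nonnegative. We first combine \eqref{eq:bochner} with arbitrary weights. In formulas on $\R^n\times(0,\infty)$, functions of $s\in[-a,\infty)$ and their derivatives are always evaluated at $s=f$.

\begin{lemma}\label{lem:general}
Let $\theta,\xi,\psi$ be smooth functions on $[-a,\infty)$. Put $\ell:=(\xi-\theta)/2$, and define $\Theta$ by $\Theta(0)=0$ and $\Theta'(z(s))=\theta(s)$. Set
\begin{align}
H&:=w\,\big[\log w+\Theta(P)\big],\label{eq:H}\\
Y&:=\big[1+\log w+\Theta(P)-P\Theta'(P)\big]\,v+\psi\,Z+\xi\,N\nu.\label{eq:Y}
\end{align}
Then, on $\{\DD U\neq0\}$,
\begin{align}
-\frac{2t}{w}\,\pa_tH+\Div Y
={}&\big|v+\ell\nu+z\ell'\,\na f\big|^2+\frac{\xi}{z}\big(|N|^2-|N\nu|^2\big)\notag\\
&+\big[z'\xi'-(z\ell')^2\big]|\na f|^2+z\,(\psi-\ell^2)'\,\langle\na f,\nu\rangle\notag\\
&+\psi-\ell^2+z\theta.\label{eq:general}
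\end{align}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the coefficient of $v$ in \eqref{eq:Y}. By the second identities in \eqref{eq:div} and \eqref{eq:P},
\[
-\frac{2t}{w}\,\pa_tH=-\Lambda\Div v-\theta\,\langle v,\nu\rangle+z\theta .
\]
We have $\na\Lambda=v-z\theta'\,\na f$. Using this, together with \eqref{eq:div}, \eqref{eq:Nnu} and \eqref{eq:bochner}, we get
\begin{align*}
\Div(\Lambda v)&=\Lambda\Div v+|v|^2-z\theta'\langle v,\na f\rangle,\\
\Div(\psi Z)&=\psi+z\psi'\langle\na f,\nu\rangle,\\
\Div(\xi N\nu)&=\xi\langle v,\nu\rangle+\frac\xi z\big(|N|^2-|N\nu|^2\big)+z'\xi'|\na f|^2+z\xi'\langle v,\na f\rangle.
\end{align*}
In the sum of the four identities, the terms that contain $v$ reduce to
\[
|v|^2+2\big\langle v,\ell\nu+z\ell'\na f\big\rangle .
\]
Completing the square gives \eqref{eq:general}.
\end{proof}

In view of \eqref{eq:model}, we want the last two lines of \eqref{eq:general} to be a constant plus a multiple of $|\na f-\nu|^2$. This amounts to a system of ordinary differential equations for the weights.

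\begin{corollary}\label{cor:ode}
Suppose that, for some function $Q$,
\begin{equation}\label{eq:ode}
z'\xi'-(z\ell')^2=Q,\qquad z\,(\psi-\ell^2)'=-2Q,\qquad \psi-\ell^2+z\theta=a^2+Q.
\end{equation}
Then, on $\{\DD U\neq0\}$,
\begin{multline}\label{eq:key}
-\frac{2t}{w}\,\pa_tH+\Div Y\\
=a^2+\big|v+\ell\nu+z\ell'\na f\big|^2+Q\,|\na f-\nu|^2+\frac\xi z\big(|N|^2-|N\nu|^2\big).
\end{multline}
\end{corollary}

The system \eqref{eq:ode} has an explicit solution with the right signs and growth. To write it down, let $\kappa:=1-a^2$ and consider the Mills ratio
\[
M(s):=\frac{1-\Phi(s)}{\varphi(s)}=\int_0^\infty e^{-s\tau-\tau^2/2}\dd\tau .
\]
It satisfies $M'=sM-1$ and $M''=M+sM'>0$, and $M'\to0$ as $s\to\infty$. Equation \eqref{eq:a} can be written in either of the forms
\begin{equation}\label{eq:a2}
\kappa\,m(\infty)=a\,\varphi(a),\qquad \kappa\,M(-a)=a.
\end{equation}

\begin{lemma}\label{lem:weights}
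Let $W:=1+\kappa M'=a^2+\kappa sM$, and define
\begin{gather*}
\ell:=\frac{\varphi(a)-\varphi}{m},\qquad \theta:=\frac Wz,\qquad \xi:=\theta+2\ell,\\
Q:=z'\xi'-(z\ell')^2,\qquad \psi:=a^2+\ell^2+Q-W.
\end{gather*}
These functions are smooth on $[-a,\infty)$ and solve \eqref{eq:ode}. Moreover:
\begin{itemize}
\item[(i)] $\theta$ is positive and bounded, and $z\theta\leq1$;
\item[(ii)] $\xi(-a)=0$, and both $Q$ and $\xi$ are positive on $(-a,\infty)$;
\item[(iii)] $\xi$ and $z\psi$ are bounded.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:a2} we have $W(-a)=0$. Since $W'=\kappa M''>0$, the function $W$ increases from $0$ to $1$. The functions $m$ and $z$ have a simple zero at $-a$, and $z'(-a)=1$. Hence $\ell$ and $\theta$ are smooth up to $-a$, and so are $\xi$, $Q$ and $\psi$. The initial values are
\[
\ell(-a)=-a,\qquad \theta(-a)=\kappa M''(-a)=\kappa\big[(1+a^2)M(-a)+a\big]=2a .
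\]
This gives $\xi(-a)=0$. As $s\to\infty$ we have $\theta\to0$ and $\ell\to\ell_\infty:=\varphi(a)/m(\infty)$. Thus (i) holds and $\xi$ is bounded.

We now compute $Q$ for $s>-a$. Put $k:=\varphi(a)/m$ and $y:=z'/z=s+1/z$, so that $zk'=-k$ and $z(1/z)'=-y$. From $m+\varphi M=m(\infty)$ and \eqref{eq:a2} we get $\kappa M/z=ak-\kappa$. Consequently,
\[
\ell=k-\frac1z,\qquad \theta=\frac{a^2}{z}+(ak-\kappa)\,s,
\]
and
\begin{equation}\label{eq:ell}
z\ell'=y-k=s-\ell,\qquad z\theta'=-a^2y+(ak-\kappa)z-aks.
\end{equation}
It follows that
\begin{align*}
Q&=y\big[z\theta'+2(y-k)\big]-(y-k)^2=y\,\big[z\theta'+y\big]-k^2\\
&=y\Big[\frac\kappa z+(ak-\kappa)(z-s)\Big]-k^2=\frac{\kappa y}{z}\big[1+M(z-s)\big]-k^2 .
\end{align*}
Multiplying by $m^2$, we find
\begin{equation}\label{eq:Q}
m^2Q=\kappa\,\alpha\beta-\varphi(a)^2,\qquad\text{where}\quad \alpha:=\varphi+sm,\quad \beta:=mM-\varphi M'.
\end{equation}
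Since $M''=M+sM'$, we have $\alpha'=m$ and $\beta'=mM'$. Therefore
\[
(\alpha\beta)'=m\,(\beta+\alpha M')=m^2(M+sM')=m^2M'',
\]
that is,
\begin{equation}\label{eq:Qprime}
(m^2Q)'=m^2W'.
\end{equation}
As $m^2Q$ vanishes at $-a$, this shows that $Q>0$ on $(-a,\infty)$. Then $z'\xi'=Q+(z\ell')^2>0$ there, and (ii) follows.

The first and third equations in \eqref{eq:ode} hold by definition. Equation \eqref{eq:Qprime} is equivalent to $z(Q-W)'=-2Q$, which is the second one.

It remains to bound $z\psi$. As $s\to\infty$, both $\alpha/s$ and $s\beta$ tend to $m(\infty)$, because $sM\to1$. By \eqref{eq:Q} we get $Q\to\kappa-\ell_\infty^2$, and so $\psi\to a^2+\kappa-1=0$. By \eqref{eq:ode} and \eqref{eq:ell},
\[
z\psi'=2\ell(s-\ell)-2Q .
\]
Hence $|\psi'|\leq Cs\varphi$ for $s\geq1$. Integrating from infinity gives $|\psi|\leq C\varphi$, so that $|z\psi|\leq C$.
\end{proof}

From now on the weights are those of Lemma \ref{lem:weights}. By (i) we have $0<\Theta'(P)\leq\min\{C,1/P\}$, whence
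\begin{equation}\label{eq:Theta}
0\leq\Theta(P)\leq C+\log(1+P).
\end{equation}
By (i) and (iii),
\begin{equation}\label{eq:Ybound}
w|Y|\leq w|v|\,\big(C+|\log w|+\log(1+P)\big)+Cw+C|\DD^2U|.
\end{equation}

\begin{remark}\upshape
The last three terms in \eqref{eq:key} measure the failure of the splitting. Suppose that they vanish on an open subset of $\{\DD U\neq0\}$, at some fixed time. Then $N$ vanishes on $\nu^\perp$. Being symmetric and of trace one, it equals $\nu\otimes\nu$, so $\nu$ is parallel. Also $\na f=\nu$, so $f$ is affine, and $v=-f\nu$ by \eqref{eq:ell}. This is the configuration \eqref{eq:model}.
\end{remark}

We can now integrate \eqref{eq:key}.

\begin{proposition}\label{prop:growth}
Let $u$ be admissible and let $0\leq\zeta\in C_c^\infty(\R^n)$. For $0<t_1<t_2$,
\begin{multline}\label{eq:integrated}
2\int\zeta H(\cdot,t_1)\dd x-2\int\zeta H(\cdot,t_2)\dd x\\
\geq a^2\int_{t_1}^{t_2}\!\!\int\zeta w\dd x\,\frac{{\rm d}t}{t}+\int_{t_1}^{t_2}\!\!\int w\,\langle Y,\DD\zeta\rangle\dd x\,\frac{{\rm d}t}{\sqrt t}.
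\end{multline}
Moreover,
\begin{equation}\label{eq:growth}
\liminf_{t\to0}\frac{2}{\log(1/t)}\int\zeta H(\cdot,t)\dd x\,\geq\,a^2\int\zeta\dd\omega .
\end{equation}
\end{proposition}

\begin{proof}
Since $\xi(-a)=0$, the quotient $\xi/z$ is smooth on $[-a,\infty)$. Thus $\xi N\nu=(\xi/z)NZ$ extends across $\{\DD U=0\}$, and $H$ and $Y$ are locally Lipschitz on $\R^n\times(0,\infty)$. The set $\{\DD U=0\}$ is negligible, so \eqref{eq:key} and Lemma \ref{lem:weights}(ii) give
\[
-2\,\pa_tH+\frac1{\sqrt t}\operatorname{div}(wY)\geq\frac{a^2w}{t}\qquad\text{almost everywhere.}
\]
Multiplying by $\zeta$ and integrating by parts, we obtain \eqref{eq:integrated}.

Let $B$ be a ball containing the support of $\zeta$. For $t\leq1$ put $L:=1+\log(1/t)$. By the first bound of Lemma \ref{lem:est}, on $B$ we have
\[
\log(1+P)=\log\Big(w+\frac{|\DD U|}{\sqrt t}\Big)-\log w\leq CL+|\log w|
\]
and $w\log^2w\leq C(1+L^2w)$. Using \eqref{eq:Ybound}, the Cauchy--Schwarz inequality and the other two bounds of that lemma, we get
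\[
\int_Bw|Y|\dd x\leq C\Big(\int_Bw|v|^2\Big)^{1/2}\Big(\int_Bw\,(L^2+\log^2w)\Big)^{1/2}+CL\leq CL .
\]
As $L/\sqrt t$ is integrable on $(0,1)$, the last term in \eqref{eq:integrated}, with $t_2=1$, stays bounded when $t_1\to0$. Finally, $\gamma_t*\zeta\to\zeta$ uniformly and in $L^1({\rm d}x)$, and hence in $L^1(\omega)$. Thus
\[
\int\zeta w\dd x=\int\gamma_t*\zeta\dd\omega\,\longrightarrow\,\int\zeta\dd\omega\qquad\text{as }t\to0 .
\]
Dividing \eqref{eq:integrated} by $\log(1/t_1)$ gives \eqref{eq:growth}.
\end{proof}

\section{Growth of the entropy and dimension bounds}\label{sec:proofs}

In this section we prove Theorems \ref{thm:crit}, \ref{thm:main} and \ref{thm:mono}. We begin with an upper bound for the entropy near a set of critical points, to be compared with \eqref{eq:growth}.

\begin{proposition}\label{prop:upper}
Let $u=E*\mu+h$ be admissible, and let $n-1<d<n$ and $K>0$. Let $F$ be a compact set such that, for every $x\in F$,
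\[
\DD u(x)=0\qquad\text{and}\qquad\mu(B_r(x))\leq Kr^d\quad\text{for all }r>0 .
\]
If $\omega(F)>0$, then $d\leq n-a^2$.
\end{proposition}

\begin{proof}
For $t\leq1$ define
\[
R:=\log\Big(1+w+\frac{|\DD U|}{\sqrt t}\Big)\geq0 .
\]
By \eqref{eq:Theta} we have $H\leq w\,(C+R)$. Fix $\varepsilon>0$, and choose $\zeta\in C_c^\infty(\R^n)$ with $0\leq\zeta\leq1$, $\zeta=1$ on $F$ and $\int_{\R^n\setminus F}\zeta\dd\omega<\varepsilon$. Since $w=\omega*\gamma_t$,
\begin{equation}\label{eq:HR}
\int\zeta H\dd x\leq C+\int\gamma_t*(\zeta R)\dd\omega .
\end{equation}

Let $x\in F$. By Lemma \ref{lem:leb} and the growth assumption on $\mu$, for every $r>0$ we have
\[
\fint_{B_r(x)}|\DD u|\leq C\,(r^{d-n+1}+r),\qquad \frac{\omega(B_r(x))}{|B_r|}\leq C\,(r^{d-n}+1),
\]
with $C$ independent of $x$. The Gaussian is an average of normalized characteristic functions of balls. Integrating these bounds in $r$, we therefore get
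\begin{align*}
(\gamma_t*|\DD U|)(x)&\leq(\gamma_{2t}*|\DD u|)(x)\leq C\,t^{(d-n+1)/2},\\
(\gamma_t*w)(x)&=(\gamma_{2t}*\omega)(x)\leq C\,t^{(d-n)/2}.
\end{align*}
By Jensen's inequality,
\[
\gamma_t*(\zeta R)\leq\gamma_t*R\leq\frac{n-d}{2}\log\frac1t+C\qquad\text{on }F .
\]

On $\R^n\setminus F$ we only use Lemma \ref{lem:est}, which gives
\[
\gamma_t*(\zeta R)\leq\Big(\frac n2\log\frac1t+C\Big)\,\gamma_t*\zeta .
\]
We insert the last two estimates in \eqref{eq:HR} and recall that $\gamma_t*\zeta\to\zeta$ in $L^1(\omega)$. The result is
\[
\limsup_{t\to0}\frac{2}{\log(1/t)}\int\zeta H\dd x\leq(n-d)\,\omega(F)+n\varepsilon .
\]
By \eqref{eq:growth}, the left-hand side is at least $a^2\omega(F)$. Letting $\varepsilon\to0$ gives $a^2\leq n-d$.
\end{proof}

The result on critical sets follows by localization.

\begin{proof}[Proof of Theorem \ref{thm:crit} (after Proposition \ref{prop:upper})]
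The domain of $u$ is covered by countably many balls $B$ whose closed doubles are contained in it, so it is enough to work in one of them. By Lemma \ref{lem:ext} we may assume that $u=E*\mu+h$ is admissible, with $\omega=\mu$ in $B$.

Let $x\in B\cap\Crit(u)$ satisfy $\ldim(\omega,x)>n-a^2$. Since $\mu$ is finite, there are a rational $d\in(n-a^2,n)$ and an integer $K$ such that $x$ belongs to the Borel set
\[
F_{d,K}:=\big\{y\in B\cap\Crit(u)\,:\,\mu(B_r(y))\leq Kr^d\text{ for all }r>0\big\}.
\]
By Proposition \ref{prop:upper}, every compact subset of $F_{d,K}$ is $\omega$-negligible. Hence so is $F_{d,K}$, and so is the countable union of these sets.
\end{proof}

We now turn to harmonic measure.

\begin{proof}[Proof of Theorem \ref{thm:main} (after Theorem \ref{thm:crit})]
We use the following classical facts, see \cite[Chapter IV]{Lan}. The measure $\omega$ is the balayage of $\delta_p$ onto $\R^n\setminus\Om$. It has mass at most one and does not charge polar sets. The function
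\[
u:=E*\omega-E(\cdot-p),
\]
which coincides in $\Om$ with the solution of \eqref{eq:pb}, is nonnegative everywhere and vanishes on $\R^n\setminus\Om$ outside a polar set. In particular, $u$ is subharmonic in $\R^n\setminus\{p\}$, with $\Delta u=\omega$, and $u=0$ holds $\omega$-almost everywhere.

Let $x$ be a point with $u(x)=0$ and $\ldim(\omega,x)>n-a^2$. We claim that $x\in\Crit(u)$. Choose $d\in(n-1,n)$ such that $\omega(B_r(x))\leq r^d$ for small $r$. For such $r$, the mean value formula for subharmonic functions gives
\[
\fint_{\pa B_r(x)}u=u(x)+\frac1{|\Sph^{n-1}|}\int_0^r\frac{\omega(B_\rho(x))}{\rho^{n-1}}\dd\rho\leq C\,r^{d-n+2}.
\]
Let $\eta_r$ be a standard mollifier supported in $B_r$. Since $u\geq0$,
\[
|(\eta_r*\DD u)(x)|=|(\DD\eta_r*u)(x)|\leq\frac Cr\fint_{B_r(x)}u\leq C\,r^{d-n+1}.
\]
By Lemmata \ref{lem:ext} and \ref{lem:leb}, the value $\DD u(x)$ is defined, and the left-hand side tends to $|\DD u(x)|$ as $r\to0$. Thus $\DD u(x)=0$, as claimed. Theorem \ref{thm:crit} now shows that $\omega$ is carried by
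\[
S:=\big\{x\,:\,\ldim(\omega,x)\leq n-a^2\big\}.
\]

Finally, let $d>n-a^2$. Every $x\in S$ is the centre of arbitrarily small balls with $\omega(B_r(x))\geq r^d$. By Vitali's lemma we can choose disjoint balls of this kind, with radii $r_i$ below any given threshold, whose fivefold dilates cover $S$. Since $\sum_ir_i^d\leq1$, we get $\mathcal H^d(S)<\infty$. Therefore $\dim_{\mathcal H}S\leq n-a^2$.
\end{proof}

We end with the global monotonicity formula.

\begin{proof}[Proof of Theorem \ref{thm:mono} (after Proposition \ref{prop:growth})]
The function $\Theta$ is the one in \eqref{eq:Theta}. Fix $0<t_1<t_2$. Since $\mu$ has compact support and $h=0$, for $t\in[t_1,t_2]$ we have
\[
w\leq Ce^{-c|x|^2},\qquad |v|+|\log w|+\log(1+P)\leq C\,(1+|x|^2),
\]
and, by \eqref{eq:kernel}, $|\DD^2U|\leq C(1+|x|)^{-n}$. Thus $H$ is integrable, and \eqref{eq:Ybound} gives $w|Y|\leq C(1+|x|)^{-n}$. Apply \eqref{eq:integrated} to $\zeta(x/\rho)$, where $\zeta=1$ near the origin. The last term is $O(1/\rho)$, and $\int w\dd x=1$. Letting $\rho\to\infty$, we obtain
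\[
\int H(\cdot,t_1)\dd x-\int H(\cdot,t_2)\dd x\geq\frac{a^2}{2}\log\frac{t_2}{t_1}.\qedhere
\]
\end{proof}

\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\section*{Appendix: small-scale behaviour of the potentials}

We collect here three elementary facts used above. The first reduces local questions to admissible functions.

\begin{lemma}\label{lem:ext}
Let $u\not\equiv-\infty$ be subharmonic in a domain containing $\overline{B}_{2r}$, and let $\mu$ be the restriction of $\Delta u$ to $B_{2r}$. There is an admissible function $E*\mu+h$, with $h$ harmonic in $B_r$, which coincides with $u$ in $B_r$.
\end{lemma}

\begin{proof}
We may take the balls centred at the origin. By the Riesz decomposition, $u=E*\mu+h_0$ in $B_{2r}$, with $h_0$ harmonic. Let $\eta\in C_c^\infty(B_{2r})$ be equal to $1$ on $B_{3r/2}$. Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $[0,r^2]$ and $\chi'=1$ on $[2r^2,\infty)$.

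The function $\Delta(\eta h_0)$ is bounded and vanishes on $B_{3r/2}$. The Laplacian of $\chi(|x|^2)$ is nonnegative, and equals $2n$ outside $B_{3r/2}$. Hence $h:=\eta h_0+\lambda\chi(|x|^2)$ has the required properties for large $\lambda$.
\end{proof}

The second fact concerns the heat flow of an admissible function.

\begin{lemma}\label{lem:est}
Let $u$ be admissible and let $B$ be a ball. There is a constant $C$ such that, for $0<t\leq1$,
\begin{gather*}
\sup_B\Big(w+\frac{|\DD U|}{\sqrt t}\Big)\leq C\,t^{-n/2},\qquad
\int_Bw\,(1+|v|^2)\dd x\leq C,\\
\int_B|\DD^2U|\dd x\leq C\Big(1+\log\frac1t\Big).
\end{gather*}
\end{lemma}

\begin{proof}
By Newton's theorem, $\DD(E*\gamma_t)(x)=\DD E(x)\int_{B_{|x|}}\gamma_t$. Together with the smoothness of $E*\gamma_1$ and scaling, this gives
\begin{equation}\label{eq:kernel}
|\DD^j(E*\gamma_t)(x)|\leq C\,(|x|+\sqrt t\,)^{2-n-j},\qquad j=1,2.
\end{equation}
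The first and second derivatives of $h*\gamma_t$ are bounded on $B$, uniformly for $t\leq1$. Since $\mu$ is finite, the first and third estimates follow, and so does $\int_Bw\leq C$. Finally, by the Cauchy--Schwarz inequality,
\[
w|v|^2=\frac{t\,|\DD w|^2}{w}\leq\int\frac{|x-y|^2}{t}\,\gamma_t(x-y)\dd\omega(y).
\]
The integral of the right-hand side over $B$ is at most $n\big(\mu(\R^n)+|B|\sup\Delta h\big)$.
\end{proof}

The last fact is that $\DD u$ is H\"older continuous in the mean at the points where $\mu$ has dimension greater than $n-1$.

\begin{lemma}\label{lem:leb}
Let $u=E*\mu+h$ be admissible and let $n-1<d<n$. If $\mu(B_r(x))\leq Kr^d$ for all $r>0$, then the integral in \eqref{eq:Du} converges absolutely, and
\[
\fint_{B_r(x)}|\DD u-\DD u(x)|\leq C\,(K\,r^{d-n+1}+r)\qquad\text{for all }r>0,
\]
where $C$ depends only on $n$, $d$ and $\sup|\DD^2h|$.
\end{lemma}

\begin{proof}
The contribution of $h$ is at most $Cr$. Summing over dyadic annuli, and using $d>n-1$ and $d<n$ respectively, we get
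\[
\int_{B_{2r}(x)}\frac{{\rm d}\mu(y)}{|x-y|^{n-1}}\leq CKr^{d-n+1},\qquad
\int_{\R^n\setminus B_{2r}(x)}\frac{{\rm d}\mu(y)}{|x-y|^{n}}\leq CKr^{d-n}.
\]
The first bound gives the absolute convergence. For $y\in B_{2r}(x)$, the average of $|\DD E(\cdot-y)|$ over $B_r(x)$ is at most $Cr^{1-n}$. For $y\notin B_{2r}(x)$ and $x'\in B_r(x)$, we have
\[
|\DD E(x'-y)-\DD E(x-y)|\leq Cr\,|x-y|^{-n}.
\]
Integrating with respect to $\mu$ gives the estimate.
\end{proof}

\end{document}
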